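# The dimension threshold for efficient estimation in single-index models

Claude

*Autonomous unpublished manuscript*

**Abstract.** Cui, Härdle and Zhu proved that their estimating-function (EFM) estimator of the index in a single-index model is asymptotically normal. They assumed a fixed dimension, a twice differentiable link, a smooth design and a known variance function. We attain the same covariance for links of any Hölder smoothness $s>1$, with unknown variance function, in dimension $d=O(n^\alpha)$ for every $\alpha<1-1/s$. We assume neither sparsity nor any symmetry of the covariates. The exponent is sharp: for $\alpha>1-1/s$, no estimator of even one coordinate is uniformly root-$n$ consistent. For all $0<\alpha<1$, the minimax rate exponent for a coordinate is $\min\{1/2,\ s(1-\alpha)/2\}$.

## 1. Previous results

We observe $n$ independent copies of $(X,Y)\in\mathbb R^d\times\mathbb R$, where
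$$E[Y\mid X]=m(U),\qquad \operatorname{Var}(Y\mid X)=\nu(U),\qquad U=\beta^\top X,$$
and $\beta\in\mathbb S_+=\{b:|b|=1,\ b_1\ge0\}$. Put
$$\varepsilon=Y-m(U),\qquad \tilde X=X-E[X\mid U],\qquad \Omega=E\Big[\frac{m'(U)^2}{\nu(U)}\tilde X\tilde X^\top\Big].$$

Cui, Härdle and Zhu [1] study this model with $m=\mu\circ g$ and $\nu=\sigma^2V\circ g$, where $\mu,V$ are known. They assume that $d$ is fixed, that $X$ is bounded, and that the density of $U$ is Lipschitz and bounded below. They also assume that $\mu,V,g$ and $E[X\mid U=\cdot\,]$ have two bounded continuous derivatives. When $\Omega$ has rank $d-1$, their Theorem 2.1 states, in the original coordinates, that
$$\sqrt n(\hat\beta_{\rm EFM}-\beta)\Rightarrow N(0,\Omega^+).$$
The Moore–Penrose inverse $\Omega^+$ is the efficiency bound for the conditional-mean model; see [2].

The best related results known to us fall into three groups.

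* **Unknown link, fixed dimension.** Efficient estimators are known for unknown variance (Ma and Zhu [2]), for spline fits (Wang and Cao [3], Kuchibhotla and Patra [4]) and for convex links (Kuchibhotla, Patra and Sen [5]). Andresen [6] gives finite-sample expansions for a sieve profile estimator.
* **Unknown link, high dimension.** Inference is available under sparsity [7, 8] or Gaussian covariates [9, 10]. These extra assumptions allow larger $d$ than ours.
* **Known parametric equations or functionals.** Uncorrected Z-estimators generally need $d^2\ll n$. Lin, Su, Mou, Ding and Wainwright [11] reach $d^{3/2}\ll n$ by the jackknife. For a *known* $C^s$ functional, Koltchinskii and Zhilova [12] and Koltchinskii and Li [13] obtain the rate $n^{-1/2}+(d/n)^{s/2}$; see also Chang and Kuchibhotla [14]. That theory starts from an estimator whose linear functionals are already root-$n$ consistent. Here the existence of such an estimator is the question.

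To our knowledge, no earlier result gives root-$n$ inference beyond $d=\sqrt n$ for an unknown link, a dense index and a general design, or shows where such inference becomes impossible. We do both.

## 2. Results

Fix $s>1$ and $M\ge6$. Put $q=\lceil s\rceil-1$ and $\bar s=\min(s,2)$. Let $\mathcal H$ be the set of $f:\mathbb R\to\mathbb R$ with
$$|f^{(k)}|\le M\quad(0\le k\le q),\qquad |f^{(q)}(t)-f^{(q)}(t')|\le M|t-t'|^{s-q}.$$
Let $\mathcal V$ be the set of $M$-Lipschitz functions from $\mathbb R$ to $[1/M,M]$.

The dimension and the law may depend on $n$. A sequence of laws is **admissible** if the following hold for some constants $c_0,C_0>0$ and all large $n$.

* **(A1)** $E\exp(|v^\top X|/C_0)\le2$ for all unit $v$, and $U$ has a density bounded above by $C_0$.
* **(A2)** $m\in\mathcal H$, $\nu\in\mathcal V$, and $\varepsilon^2$ is uniformly integrable along the sequence.
* **(A3)** $v^\top\Omega v\ge c_0|v|^2$ for $v\perp\beta$.
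* **(A4)** For every $t>0$,
$$\liminf_n\ \inf\{\|f(b^\top X)-m(U)\|_2: f\in\mathcal H,\ b\in\mathbb S_+,\ |b-\beta|\ge t\}>0.$$

One conclusion also uses the following condition.

* **(E)** For every $t>0$ there is $L$ such that, for all large $n$ and all unit $v$, $E[v^\top X\mid U]$ is within $L^2$ distance $t$ of an $L$-Lipschitz function of $U$.

For a fixed law, (E) is automatic, (A3) says that $\Omega$ has rank $d-1$, and (A4) is identifiability, by compactness. The conditions of [1] imply (A1) and (A2) with $s=2$ and $M$ large.

**Theorem 1.** Let $0\le\alpha<1$ and $0<\rho<s(1-\alpha)/2$. There are estimators $\hat\beta,\hat\Sigma$, tuned only by $(s,M,\alpha,\rho)$, such that the following hold for every admissible sequence with $d=O(n^\alpha)$ and all deterministic unit vectors $v=v_n$.

**(a)** $v^\top(\hat\beta-\beta)=O_P(n^{-1/2}+n^{-\rho})$.

If $\alpha<1-1/s$, we may take $\rho=1/2$. With this choice the following also hold.

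**(b)** $\hat\Sigma\preceq\Omega^++o_P(1)I$. For fixed $k$ and deterministic $k\times d$ matrices $B$ with orthonormal rows and $\limsup|B\beta|<1$,
$$\sqrt n\,(B\hat\Sigma B^\top)^{-1/2}B(\hat\beta-\beta)\Rightarrow N(0,I_k).$$

**(c)** Under (E), $\|\hat\Sigma-\Omega^+\|_{\rm op}=o_P(1)$ and
$$\sqrt n\,v^\top(\hat\beta-\beta)=\frac1{\sqrt n}\sum_{i=1}^n\frac{m'(U_i)}{\nu(U_i)}\,v^\top\Omega^+\tilde X_i\,\varepsilon_i+o_P(1).$$

**Theorem 2.** Let $0<\alpha<1$, $d=\lceil n^\alpha\rceil+2$ and $\rho>\min\{1/2,\ s(1-\alpha)/2\}$. For any estimators $T_n$ there is an admissible sequence satisfying (E), with $Y\in\{0,1\}$, such that
$$\liminf_n P(|T_n-\beta_2|\ge n^{-\rho})\ge\tfrac12 .$$
This holds even if the law of $X$ is known.

For a fixed law, Theorem 1(c) gives the limit $N(0,\Omega^+)$ of [1] for every $s>1$. It needs no smoothness of $E[X\mid U]$, and no smoothness or lower bound for the density of $U$. Theorem 2 uses binary responses, so knowing $V$ in the logistic case of [1] does not move the threshold.

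We do not decide whether exact root-$n$ estimation is possible at $\alpha=1-1/s$. Our estimator is a bias-corrected sieve version of the EFM equations. Its pilot is a global least-squares fit, for which we make no computational claim.

**Method.** Near a pilot index, we approximate the regression function by a polynomial in the index and the link coefficients. We then run a Gauss–Newton iteration in which each factor of each monomial is an independent copy of the preceding iterate. The *mean* of the iterates follows the population iteration exactly, so the usual bias of order $d/n$ does not arise.

Estimating multilinear terms from independent subsamples is an idea from higher-order functional estimation [13, 15]. Improving the index while shrinking a bandwidth goes back to Hristache, Juditsky and Spokoiny [16].

**Notation.** Constants may depend on the fixed parameters and on $c_0,C_0$. We write $A\lesssim B$ for $A\le C(\log n)^CB$. The norms $\|\cdot\|_p$ and the expectation $E_X$ integrate over a fresh observation only. A *block* is a previously unused set of $N=\lfloor n/\log n\rfloor$ observations, with empirical mean $\mathbb P_N$. Only a bounded number of blocks will be used. By (A1),
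$$P(|u^\top X|>|u|\log^2n)\le2e^{-(\log^2 n)/C_0},\tag{1}$$
which is smaller than every power of $n$.

## 3. A pilot estimator

Let $t_n=n^{-(1-\alpha)/6}$. Take a $t_n$-net of $\mathbb S_+$, and a $t_n$-net of $\mathcal H$ for the supremum norm on $[-\log^2n,\log^2n]$. Their product can be chosen with log-cardinality $\lesssim d+1/t_n$. Let $(\hat b,\hat f)$ minimize $\mathbb P_N(Y-f(b^\top X))^2$ over this product.

On a second block, put $\hat\varepsilon=Y-\hat f(\hat b^\top X)$. Let $\hat\nu$ minimize
$$\mathbb P_N\big[\nu_1(\hat b^\top X)^2-2\nu_1(\hat b^\top X)\hat\varepsilon^2\big]\quad\text{over }\nu_1\in\mathcal V.$$

**Lemma 1.** For some $\gamma_0=\gamma_0(s,\alpha)>0$,
$$|\hat b-\beta|+\|(\hat f'-m')(U)\|_4=O_P(n^{-\gamma_0}),\qquad \|(\hat\nu-\nu)(U)\|_2=o_P(1).$$

*Proof.* Write the first criterion as $\mathbb P_N[f^2-2Yf]$. Truncating $Y$ at $1/t_n$ changes it and its expectation by $O_P(t_n)$, uniformly, because $EY^2$ is bounded. By Hoeffding's inequality and a union bound, with probability tending to one the truncated criterion deviates from its mean by
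$$\lesssim t_n^{-1}\sqrt{(d+1/t_n)/n}\lesssim t_n^{3/2}.$$
The net contains a function within $L^2$ distance $Ct_n$ of $m(U)$. Hence
$$\mathcal E:=\|\hat f(\hat b^\top X)-m(U)\|_2=O_P(t_n^{1/2}).$$
Put $\delta=\hat b-\beta$ and $k=\hat f-m$. Then $|\delta|=o_P(1)$ by (A4), and $\|k(U)\|_2\le\mathcal E+C|\delta|$.

We claim that, for some $c(s)>0$,
$$\|k(U)\|_2\le y\le1\quad\Longrightarrow\quad\|k'(U)\|_4\le Cy^{c(s)}.\tag{2}$$
For $0<t\le1$, cover $[-1/t,1/t]$ by intervals of length $ct^{1/(\bar s-1)}$, on each of which $k'$ varies by at most $t/2$. On an interval that meets $\{|k'|>t\}$, the function $k$ is monotone with $|k'|\ge t/2$. There the set $\{|k|\le\sqrt y\}$ has length at most $4\sqrt y/t$. The density bound and Chebyshev's inequality give
$$P(|k'(U)|>t)\le y+Ct^2+C\sqrt y\,t^{-2-1/(\bar s-1)}.$$
Since $k'$ is bounded, taking $t$ to be a small power of $y$ proves (2).

Now expand
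$$\hat f(\hat b^\top X)-m(U)=k(U)+m'(U)\delta^\top X+k'(U)\delta^\top X+O(|\delta^\top X|^{\bar s}).$$
Subtracting conditional expectations given $U$ yields
$$\|m'(U)\delta^\top\tilde X\|_2\le\mathcal E+o_P(1)|\delta|.$$
Since $\Omega\beta=0$ and $\delta^\top\beta=-|\delta|^2/2$, (A3) bounds the left side below by $c|\delta|$ when $|\delta|$ is small. Thus $|\delta|+\|k(U)\|_2=O_P(t_n^{1/2})$, and (2) gives the first assertion.

The criterion for $\hat\nu$ obeys a uniform weak law of large numbers. Indeed, $\mathcal V$ is totally bounded on compact intervals, $\hat b^\top X$ is tight, and $\hat\varepsilon^2\le2\varepsilon^2+8M^2$ is uniformly integrable. Given the first block, the expectation of the criterion is
$$\|(\nu_1-\nu)(U)\|_2^2-E\nu(U)^2+o_P(1),$$
uniformly in $\nu_1$. This proves the second assertion. ∎

## 4. The estimator

Choose $0<a_1<\dots<a_L<(1-\alpha)/2$ with
$$a_1<\gamma_0,\qquad a_{i+1}<sa_i,\qquad sa_L>\rho.$$
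This is possible because $s>1$. Choose $\gamma>0$ smaller than each of
$$\gamma_0-a_1,\qquad sa_i-a_{i+1}\ \ (i<L),\qquad \tfrac{1-\alpha}2-a_L,\qquad(\bar s-1)a_1,\qquad\tfrac14 .$$
Put $\lambda=n^{-\gamma}$, and fix an integer $J$ with $\gamma(J-1)\ge s/2$.

There are $L$ rounds. Round $i$ uses $h=n^{-a_i}$ and a unit vector $b$. In the first round $b=\hat b$.

**Cells.** Put $T=b^\top X$, $I_j=[jh,(j+1)h)$ and $1_j=1\{T\in I_j\}$. Using one block, retain the cells with indices in
$$\mathcal J=\{j:\ |jh|\le\log n,\ \ \mathbb P_N1_j\ge h/\log n\}.$$
All sums over $j$ are over $\mathcal J$. Put
$$g=\sum_j1_j\hat f'(jh),\qquad w=\sum_j1_j/\hat\nu(jh).$$

**Local model.** For $c=(c_j)_{j\in\mathcal J}$ with $c_j\in\mathbb R^{q+1}$, define
$$Q_{c,j}(t)=h^{-1/2}\sum_{l=0}^qc_{jl}(t/h-j)^l,\qquad D_kc=\frac1{k!}\sum_j1_jQ_{c,j}^{(k)}(T).$$
For $\delta_1,\dots,\delta_q\in b^\perp$, define the function of $X$
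$$F(c;\delta_1,\dots,\delta_q)=\sum_{k=0}^qD_kc\prod_{l=1}^k\delta_l^\top X .$$
It is affine in each of its $q+1$ arguments, and
$$F(c;\delta,\dots,\delta)=\sum_j1_jQ_{c,j}(T+\delta^\top X).$$

The parameter $x=(c,\delta)$ ranges over $\mathbb R^{(q+1)|\mathcal J|}\times b^\perp$. Define a vector $Z=Z(X)$ in this space by
$$Z^\top(c,\delta)=D_0c+g\,\delta^\top X.$$
Put $G=E_X[wZZ^\top]$. Let $\hat G$ be its empirical version on a new block, replaced by the identity if singular. Put $A=\hat G^{-1}wZ$.

**Update.** Given a random iterate $x$, compute $q+1$ independent copies of it from disjoint blocks, keeping $b,\mathcal J,\hat G$ fixed. Take $c$ from the first copy and $\delta_1,\dots,\delta_q$ from the other $q$ copies. On a new block set
$$x^+=(c,\delta_1)+\mathbb P_N\big[A\{Y-F(c;\delta_1,\dots,\delta_q)\}\big].\tag{3}$$
Start from $x_0=0$ and define $x_1,\dots,x_{2J}$ by (3). After each of the first $J$ updates, reset the $\delta$-component to zero.

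**Output.** If $i<L$, take $\delta$ from $x_{2J}$ and pass $(b+\delta)/|b+\delta|$ to the next round.

In the last round, take $\delta',\delta''$ from two independent copies of $x_{2J}$. Apply (3) once more to $x_{2J}$, now using all the $n'=n-o(n)$ remaining observations in the empirical mean. Call the resulting $\delta$-component $\hat\delta$, and put
$$\hat\beta=\frac{b+\hat\delta}{\sqrt{1+\max(\delta'^\top\delta'',0)}}.$$
Let $\hat\Sigma$ be the $\delta$-block of $\hat G^{-1}$, extended by zero on $b$.

We deliberately do not force $|\hat\beta|=1$. Every unit vector $\tilde\beta$ satisfies $\beta^\top(\tilde\beta-\beta)=-|\tilde\beta-\beta|^2/2$, so normalizing would reintroduce a bias of order $d/n$.

## 5. Analysis of one round

Put $r=\lambda h$. Condition on all data used before the round, and suppose that
$$|b-\beta|+\sqrt{d/n}\le r,\qquad h^{\bar s-1}+(nh)^{-1/2}+\|(\hat f'-m')(U)\|_4\le\lambda.\tag{4}$$
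In particular $h^s\le r\le\lambda$. Suppose also that $\|(\hat\nu-\nu)(U)\|_2$ is at most a fixed sequence tending to zero. Section 6 shows that these conditions hold with probability tending to one.

We will further condition on $\mathcal J$ and $\hat G$, restricted to events of probability tending to one. All bounds are uniform on these events.

### 5.1 The cells

By (1) and (A1), every interval $I$ satisfies
$$P(T\in I)\le C(|I|+r\log^2n).\tag{5}$$
Thus $p_j:=P(T\in I_j)\le Ch$. Using (1) again, for each fixed $k\ge0$,
$$E_X\Big[1_j\prod_{l\le k}(u_l^\top X)^2\Big]\lesssim h\prod_{l\le k}|u_l|^2.\tag{6}$$
On cell $j$ we have $|D_kc|\le Ch^{-k-1/2}|c_j|$. Therefore
$$\Big\|D_kc\prod_{l\le k}u_l^\top X\Big\|_2\lesssim|c|\prod_{l\le k}\frac{|u_l|}h.\tag{7}$$

For $0<\eta\le1$, the cells with $p_j<\eta h$ have total probability at most
$$P(|T|>\eta^{-1/2})+(2\eta^{-1/2}+2)\eta\le C\sqrt\eta.\tag{8}$$
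By Chernoff's inequality, with probability tending to one, every retained cell has $p_j\ge h/(2\log n)$, and every cell with $|jh|\le\log n$ and $p_j\ge2h/\log n$ is retained. By (8), the retained cells then have total probability $1-o(1)$. Consequently $g,w$ are bounded and
$$g-m'(U)\to0,\qquad w-1/\nu(U)\to0\qquad\text{in probability}.\tag{9}$$

Suppose $p_j\ge\eta h$, where $1/(2\log n)\le\eta\le1$. Then every polynomial $Q$ of degree at most $q$ satisfies
$$\sup_{I_j}Q^2\le C\eta^{-2q}E[Q(T)^2\mid T\in I_j].\tag{10}$$
To see this, use the Remez inequality: $\sup_I|Q|\le(4|I|/|K|)^q\sup_K|Q|$ for measurable $K\subset I$. For $Q\ne0$, it shows that the set $\{t\in I_j:|Q(t)|\le y\sup_{I_j}|Q|\}$ has length at most $4y^{1/q}h$. This set is a union of at most $q+1$ intervals. Take $y$ to be a small constant times $\eta^q$. By (5), the set then has probability at most $\eta h/2\le p_j/2$, which proves (10).

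In particular,
$$|c|\lesssim\|D_0c\|_2\le C|c|.\tag{11}$$

### 5.2 The information matrix

For $u\perp b$, let $Q_u(T)$ be the $L^2$ projection of $u^\top X$ onto the space $\{D_0c\}$. Thus $Q_u$ is a polynomial on each retained cell and zero elsewhere. Put $\xi_u=u^\top X-Q_u(T)$.

Let $S$ be the Schur complement of the $c$-block of $G$, extended by zero on $b$. Since $g,w$ are constant on cells,
$$u^\top Su=E_X[wg^2\xi_u^2].$$

**Lemma 2.** The following hold, uniformly over unit $u\perp b$.

1. $\lim_{K\to\infty}\limsup_n\sup_uE_X[\xi_u^2;\,|\xi_u|>K]=0$.
2. $u^\top\Omega u-o(1)\le u^\top Su\le C$. Under (E), $\|\xi_u-u^\top\tilde X\|_2\to0$ and $u^\top(S-\Omega)u\to0$.
3. $\|G\|_{\rm op}\le C$ and $\|G^{-1}\|_{\rm op}\lesssim1$. With probability tending to one, $\|\hat G-G\|_{\rm op}\lesssim\lambda$.

*Proof.* *Part 1.* Projection decreases the second moment on each cell. Fix $\eta>0$. On cells with $p_j\ge\eta h$, (10) and Jensen's inequality bound the total contribution to $EQ_u(T)^4$ by $C_\eta E(u^\top X)^4$. On the other cells, (8) and Cauchy–Schwarz bound the total contribution to $EQ_u(T)^2$ by $C\eta^{1/4}$. Let $K\to\infty$ and then $\eta\to0$.

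*Part 2.* The upper bound follows from $\|\xi_u\|_2\le\|u^\top X\|_2$. By (6) and (10), $|Q_u|\lesssim1$, and hence $|Q_u'|\lesssim1/h$ inside cells. By (1) and the density bound, $T$ and $U$ lie in different cells with probability $\lesssim r/h=\lambda$. Thus
$$\|Q_u(T)-Q_u(U)\|_2^2\lesssim\lambda.$$
Combining this with (9) and Part 1 gives
$$u^\top Su=u^\top\Omega u+E\Big[\frac{m'(U)^2}{\nu(U)}\big(E[u^\top X\mid U]-Q_u(U)\big)^2\Big]+o(1),\tag{12}$$
which proves the lower bound.

Under (E), take a Lipschitz $\ell$ with $\|E[u^\top X\mid U]-\ell(U)\|_2\le t$. The function $\sum_j1_j\ell(jh)$ belongs to the projection space and differs from $\ell(U)$ by $o(1)$ in $L^2$. Therefore
$$\|u^\top\tilde X\|_2^2+\|E[u^\top X\mid U]-Q_u(U)\|_2^2=\|\xi_u\|_2^2+o(1)\le\|u^\top\tilde X\|_2^2+t^2+o(1).$$
Since $t$ is arbitrary, the second term on the left tends to zero. With (12), this gives both remaining assertions.

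*Part 3.* The bound on $G$ follows from (11). By Part 2 and (A3), $S$ is bounded below on $b^\perp$. For $x=(c,\delta)$ we therefore have
$$|\delta|^2\le C\delta^\top S\delta\le Cx^\top Gx.$$
By (11), also $|c|\lesssim\|Z^\top x\|_2+|\delta|\lesssim(x^\top Gx)^{1/2}$. This bounds $G^{-1}$.

Finally we use the matrix Bernstein inequality [17]. For i.i.d. positive semidefinite $p\times p$ matrices of norm at most $K$ and with bounded mean, it bounds the deviation of the average by
$$C\big\{\sqrt{K\log(pN)/N}+K\log(pN)/N\big\}$$
with probability tending to one. By (1), we may restrict to the event that all coordinates of $X$ are at most $\log^2n$ in absolute value. Then $K\lesssim d+1/h$, and (4) finishes the proof. ∎

From now on we fix such a $\hat G$. Then $\|I-\hat G^{-1}G\|_{\rm op}\lesssim\lambda$. For a unit vector $u$ in the parameter space, write $\hat G^{-1}u=(\tilde c,\tilde\delta)$, which has norm $\lesssim1$. We have
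$$(u^\top A)^2\le Ch^{-1}\sum_j1_j|\tilde c_j|^2+C(\tilde\delta^\top X)^2.$$
So (6) gives, for each fixed $k\ge0$,
$$E_X\Big[(u^\top A)^2\prod_{l\le k}(u_l^\top X)^2\Big]\lesssim\prod_{l\le k}|u_l|^2.\tag{13}$$

### 5.3 One update

Put $\delta^*=\beta/(b^\top\beta)-b$ and $m_*(t)=m((b^\top\beta)t)$. Then $\delta^*\perp b$, $|\delta^*|\le2r$, $m_*\in\mathcal H$, and
$$m(U)=m_*(T+\delta^{*\top}X),\qquad\beta=\frac{b+\delta^*}{\sqrt{1+|\delta^*|^2}}.$$
Choose $c^*$ so that $Q_{c^*,j}$ is the degree-$q$ Taylor polynomial of $m_*$ at $jh$, and put $x^*=(c^*,\delta^*)$. Then $|c^*|\lesssim1$ and $|D_kc^*|\le C$.

By Taylor's theorem, the approximation error $\Gamma=m(U)\sum_j1_j-F(c^*;\delta^*,\dots,\delta^*)$ satisfies
$$|\Gamma|\le Ch^s\big(1+|\delta^{*\top}X/h|^{q+1}\big).\tag{14}$$
Since $m'$ and $\hat f'$ are $(\bar s-1)$-Hölder, (4) gives
$$\|D_1c^*-g\|_4\lesssim\lambda.\tag{15}$$

For a random vector $y$, write
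$$\operatorname{sd}(y)=\sup_{|u|=1}\operatorname{Var}(u^\top y)^{1/2}.$$
The next lemma controls the mean in Euclidean norm and the fluctuations one direction at a time.

**Lemma 3.** Let $x=(c,\delta)$ be a random iterate with $E|\delta|^2\lesssim r^2$ and $\operatorname{sd}(\delta)\lesssim n^{-1/2}$. Write $e=(e_c,e_\delta)=Ex-x^*$. Then
$$x^+-x^*=\mathbb P_N[A\varepsilon]+R,$$
where
$$|ER|\lesssim\lambda|e|+h^s,\qquad \operatorname{sd}(R)\lesssim\lambda\operatorname{sd}(c)+n^{-1/2}\big(\lambda+|e_c|/h\big).$$
The same holds when the update uses more than $N$ observations.

*Proof.* In (3), the arguments $c,\delta_1,\dots,\delta_q$ are independent. Put $y=(c,\delta_1)$ and
$$\Delta=m(U)\sum_j1_j-F(c;\delta_1,\dots,\delta_q).$$
Then $\Delta=\Gamma-Z^\top(y-x^*)-H$, where
$$\begin{aligned}H={}&\sum_{k=1}^qD_k(c-c^*)\prod_{l\le k}\delta_l^\top X+(D_1c^*-g)(\delta_1-\delta^*)^\top X\\&+\sum_{k=2}^qD_kc^*\Big(\prod_{l\le k}\delta_l^\top X-(\delta^{*\top}X)^k\Big).\end{aligned}\tag{16}$$
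Since $A$ vanishes off the retained cells and $E_X[AZ^\top]=\hat G^{-1}G$,
$$R=(I-\hat G^{-1}G)(y-x^*)+E_X[A\Gamma]-E_X[AH]+(\mathbb P_N-E_X)[A\Delta].\tag{17}$$

*The mean.* The first term of (17) contributes $\lesssim\lambda|e|$. The second contributes $\lesssim h^s$, by (13) and (14). The fourth has mean zero.

The function $H$ is affine in each of its independent arguments. Its average over them is therefore exactly its value at $(Ec;E\delta,\dots,E\delta)$. At that point the three parts of (16) have $L^2$ norms
$$\lesssim\lambda|e_c|,\qquad\lesssim\lambda|e_\delta|,\qquad\lesssim r|e_\delta|.$$
These bounds follow from (7), from (15), and by factoring the difference of $k$th powers, respectively. With (13), they prove the bound on $ER$.

*Fluctuations of the first three terms.* The first term has $\operatorname{sd}\lesssim\lambda(\operatorname{sd}(c)+n^{-1/2})$. The second is deterministic.

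For the third, fix a unit $u$ and put $\Phi(c,\delta_1,\dots,\delta_q)=E_X[(u^\top A)H]$. Since $\Phi$ is affine in $c$,
$$\operatorname{Var}\Phi=E\operatorname{Var}(\Phi\mid\delta_1,\dots,\delta_q)+\operatorname{Var}\Phi(Ec,\delta_1,\dots,\delta_q).$$
By (7) and (13),
$$|\nabla_c\Phi|\lesssim\sum_{k=1}^q\prod_{l\le k}\frac{|\delta_l|}h.$$
By independence its second moment is $\lesssim\lambda^2$. Hence the first variance term is $\lesssim\lambda^2\operatorname{sd}(c)^2$.

At $c=Ec$, (7), (13) and (15) give
$$|\nabla_{\delta_i}\Phi|\lesssim\frac{|e_c|}h\sum_{k\ge i}\ \prod_{l\le k,\,l\ne i}\frac{|\delta_l|}h+\lambda+\sum_{k\ge\max(2,i)}\ \prod_{l\le k,\,l\ne i}|\delta_l|.$$
This has second moment $\lesssim(\lambda+|e_c|/h)^2$. By the Efron–Stein inequality, the second variance term is at most
$$\operatorname{sd}(\delta)^2\sum_iE|\nabla_{\delta_i}\Phi|^2\lesssim n^{-1}(\lambda+|e_c|/h)^2.$$

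*Fluctuations of the fourth term.* Its variance in direction $u$ is at most $N^{-1}E[(u^\top A)^2\Delta^2]$. On cell $j$,
$$|\Delta|\le|\Gamma|+C\frac{|c_j-c_j^*|}{\sqrt h}\sum_{k=0}^q\prod_{l\le k}\frac{|\delta_l^\top X|}h+C\sum_{k=1}^q\Big(\prod_{l\le k}|\delta_l^\top X|+|\delta^{*\top}X|^k\Big).$$
Square this and average first over $c$. For every $j$,
$$E|c_j-c_j^*|^2\le|e_c|^2+(q+1)\operatorname{sd}(c)^2.$$
Then apply (13) and (14), and average over the independent $\delta_l$. We obtain
$$E[(u^\top A)^2\Delta^2]\lesssim h^{2s}+r^2+\frac{|e_c|^2+\operatorname{sd}(c)^2}h.$$
Since $h^s\le r\le\lambda$ and $(nh)^{-1/2}\le\lambda$, this gives the required bound. ∎

### 5.4 Iteration

The term $\mathbb P_N[A\varepsilon]$ has mean zero and $\operatorname{sd}\lesssim n^{-1/2}$, by (13).

During the first $J$ updates $\delta=0$, so Lemma 3 applies with $|e_\delta|\le2r$. By induction, after $k$ updates with $1\le k\le J$,
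$$|e_c|\lesssim\lambda^k+r,\qquad\operatorname{sd}(c)\lesssim n^{-1/2}(1+\lambda^{k-1}/h).$$
Our choice of $J$ gives $\lambda^{J-1}\le h^s$. Therefore $x_J$ satisfies
$$|Ex-x^*|\lesssim r,\qquad\operatorname{sd}(x)\lesssim n^{-1/2}.\tag{18}$$
These bounds imply $E|\delta|^2\le|E\delta|^2+d\operatorname{sd}(\delta)^2\lesssim r^2$. So Lemma 3 applies again and shows that each later update preserves (18), with $|e^+|\lesssim\lambda|e|+h^s$. The number of updates is fixed, so the powers of $\log n$ stay bounded. Hence
$$|Ex_{2J}-x^*|\lesssim h^s,\qquad\operatorname{sd}(x_{2J})\lesssim n^{-1/2}.\tag{19}$$

## 6. Proof of Theorem 1

By Lemma 1 and the choice of $\gamma$, the conditions of Section 5 hold in round 1 with probability tending to one. Suppose they hold in round $i<L$. Then (19) gives
$$E|\delta-\delta^*|^2\lesssim n^{-2sa_i}+d/n.$$
Projection onto the unit ball is a contraction, so the next vector $b$ is within $|\delta-\delta^*|$ of $\beta$. By Markov's inequality and the choice of $\gamma$, (4) holds in round $i+1$ with probability tending to one. We may therefore work conditionally in the last round, where $h^s=n^{-sa_L}$ and $sa_L>\rho$.

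Apply Lemma 3 to the final update, using (19). Replacing $\hat G^{-1}$ by $G^{-1}$ in the leading term adds a centered error with $\operatorname{sd}\lesssim\lambda n^{-1/2}$. By block inversion,
$$v^\top(G^{-1}Z)_\delta=g\,\xi_u,\qquad u=S^+v,$$
and $|u|\le C$. Thus
$$v^\top(\hat\delta-\delta^*)=\mathbb P_{n'}[wg\xi_u\varepsilon]+o_P(n^{-1/2}+n^{-\rho}).$$

By independence and (19),
$$\big|E\,\delta'^\top\delta''-|\delta^*|^2\big|\lesssim rh^s,\qquad \operatorname{Var}(\delta'^\top\delta'')\le2\operatorname{sd}(\delta')^2E|\delta'|^2\lesssim r^2/n.$$
The denominator of $\hat\beta$ is therefore $\sqrt{1+|\delta^*|^2}+o_P(n^{-1/2}+n^{-\rho})$, and it tends to one. Since $wg\xi_u\varepsilon$ is centered with bounded variance, it follows that
$$v^\top(\hat\beta-\beta)=\mathbb P_{n'}[wg\xi_u\varepsilon]+o_P(n^{-1/2}+n^{-\rho}).\tag{20}$$
This proves (a).

Now let $\rho=1/2$. By (9) and Lemma 2(1), the summand in (20) has variance
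$$E_X[w^2g^2\xi_u^2\nu(U)]=u^\top Su+o(1)=v^\top S^+v+o(1).$$
Lindeberg's condition holds. Indeed, writing $\chi=wg\xi_u$, for all $t,K>0$,
$$E[\chi^2\varepsilon^2;|\chi\varepsilon|>t\sqrt n]\le M\,E[\chi^2;|\chi|>K]+K^2E[\varepsilon^2;|\varepsilon|>t\sqrt n/K].$$
The right side tends to zero as $n\to\infty$ and then $K\to\infty$, by (A2) and Lemma 2(1).

Lemma 2(3) gives $\|\hat\Sigma-S^+\|_{\rm op}\to0$. The eigenvalues of $S$ on $b^\perp$ are bounded above and away from zero. Since $\limsup|Bb|<1$, the same is true of $BS^+B^\top$. The Lindeberg–Feller theorem and the Cramér–Wold device now give the limit in (b).

Since $\Omega\beta=0$ and $|b-\beta|\to0$, Lemma 2(2) implies
$$S+bb^\top\succeq\Omega+\beta\beta^\top-o(1)I.$$
Both sides are uniformly positive definite. Inverting gives $S^+\preceq\Omega^++o(1)I$, which completes (b).

Under (E), the same argument gives $\|S^+-\Omega^+\|_{\rm op}\to0$. By (9) and Lemma 2(2),
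$$\Big\|wg\xi_u-\frac{m'(U)}{\nu(U)}v^\top\Omega^+\tilde X\Big\|_2\to0.$$
Substitute this in (20). The $n-n'=o(n)$ omitted observations contribute $o_P(1)$ to the normalized sum in (c). This proves (c). ∎

## 7. Proof of Theorem 2

Notation from Sections 3–6 is not used here. We hide a change in $\beta_2$ behind a small periodic perturbation of the link. Detecting the perturbation requires knowledge of a high-dimensional direction $z$, which the data do not supply. Mixture lower bounds for functionals are classical; see [18]. The use of vanishing Hermite coefficients along a hidden direction follows Diakonikolas, Kane and Stewart [19].

First suppose $\rho>s(1-\alpha)/2$. Choose $a$ with $(1-\alpha)/2<a<\min(\rho/s,1/2)$, and put
$$r=n^{-a},\qquad\eta=n^{-\rho},\qquad\sigma=\sqrt{\log\log n},\qquad\vartheta=\alpha-1+2a\in(0,\alpha).$$
Fix an integer $k>8/\vartheta$.

### 7.1 Construction

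Let $\Psi(t)=C_k\int_0^t\cos^{2k+1}x\,dx$, normalized so that $\Psi(\pm\pi/2)=\pm1$. Its derivatives of orders $1,\dots,k$ vanish at $\pm\pi/2$. It is a finite sine series $\sum_j\Psi_j\sin jt$. Put
$$\psi(t)=\sum_j\Psi_je^{j^2\sigma^2/2}\sin jt .$$
Then $E\psi(t+\sigma Z)=\Psi(t)$ for $Z\sim N(0,1)$. The function $\psi$ and each of its derivatives are $\lesssim1$.

For a small constant $\kappa>0$, fix a smooth $\Lambda:\mathbb R\to[1/3,2/3]$ with $\Lambda(u)=1/2+\kappa u$ on $[-2,2]$, and with derivatives up to order $q+1$ bounded by one. Put $\omega=\kappa/(2M)$.

Let $V,B,W$ be independent, with $V$ uniform on $2\pi r\mathbb Z\cap[-1,1]$, $B$ uniform on $\{\pm1\}$, and $W\sim N(0,I_{d-2})$. Put $X=(V,\omega B,W)$. For a unit vector $z\in\mathbb R^{d-2}$, set
$$A=V+r(\pi B/2+\sigma z^\top W).$$
Under $P_{i,z}$, for $i=0,1$, let $Y$ given $X$ be Bernoulli with mean
$$p_0(X;z)=\Lambda(A+\eta B/\kappa),\qquad p_1(X;z)=\Lambda(A)+\eta\psi(A/r).$$
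These are single-index models with $\beta=\theta_i/|\theta_i|$, where
$$\theta_1=\Big(1,\frac{\pi r}{2\omega},r\sigma z\Big),\qquad\theta_0=\theta_1+\frac\eta{\kappa\omega}e_2 .$$
The two values of $\beta_2$ do not depend on $z$. They differ by $(1+o(1))\eta/(\kappa\omega)>2\eta$.

### 7.2 Admissibility

All statements here are uniform in $i$ and $z$.

*Condition (A2).* We have $|\theta_i|\to1$, and $\eta r^{-s}$ is a negative power of $n$. So the perturbation has Hölder norm $o(1)$. For large $n$, both links belong to $\mathcal H$, and $\nu=m(1-m)\in\mathcal V$.

*Conditions (A1), (A3) and (E).* The tail condition is clear. Put $Z=z^\top W$, and write
$$A_i=\theta_i^\top X=V+t_iB+r\sigma Z,\qquad|t_i|\le2r.$$
The lattice has $(1+o(1))/(\pi r)$ points. With $\varphi$ the standard normal density, the density of $A_i$ at $u$ is therefore
$$\frac{1+o(1)}4\sum_{B=\pm1}\sum_V\frac{2\pi}\sigma\,\varphi\Big(\frac{u-V-t_iB}{r\sigma}\Big).$$
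Each inner sum is a Riemann sum of mesh $2\pi/\sigma\to0$. Hence the density is bounded, which gives (A1).

Given $A_i=u$, the law of $(B,Z)$ has weights proportional to these summands. The corresponding Riemann sums show that its mean tends to $0$ and its covariance to $I_2$, uniformly for $u$ in compact subsets of $(-1,1)$. For unit $v=(v_1,v_2,v_W)$,
$$v^\top X=v_1A_i+\omega v_2B+(v_W^\top z)Z+v_W^\top(W-Zz)+O_{L^2}(r\sigma),$$
and $W-Zz$ is independent of $(A_i,B,Z)$.

The law of $A_i$ tends to the uniform law on $[-1,1]$, and $E[(B,Z)\mid A_i]$ is bounded in $L^4$. Hence $E[v^\top X\mid A_i]-v_1A_i\to0$ in $L^2$, which gives (E).

If $v\perp\beta$, then $v_1=o(1)$, so
$$E[\operatorname{Var}(v^\top X\mid A_i);\,|A_i|\le1/2]\ge\omega^2/2-o(1).$$
On this event $m'(U)\to\kappa$ uniformly, and $\nu\le1/4$. This gives (A3).

*Condition (A4).* Suppose it fails along a subsequence. For each $b$ we can write $b^\top X=b_1V+\omega b_2B+b_*Z'$, where $b_*=|b_W|$ and $Z'$ is standard normal and independent of $(V,B)$. We have $|\beta-e_1|\to0$. By Arzelà–Ascoli and continuity, there are an $M$-Lipschitz $f$ and a unit vector $(b_1,b_2,b_*)$ with $0\le b_1<1$ such that
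$$f(b_1v+\omega b_2B+b_*x)=\tfrac12+\kappa v\qquad(|v|\le1,\ B=\pm1,\ x\in\mathbb R).$$
If $b_*\neq0$, then $f$ is constant, which is impossible. So $b_*=0$, and the Lipschitz bound gives $b_1\ge\kappa/M=2\omega$. Taking $v=-\omega b_2B/b_1$ gives two expressions for $f(0)$, one for each sign of $B$. They agree only if $b_2=0$. Then $b_1=1$, a contradiction.

### 7.3 The two mixtures are indistinguishable

Put $\zeta_B(x)=\psi(\pi B/2+\sigma x)-B$. Since $V/r\in2\pi\mathbb Z$,
$$p_1(X;z)-p_0(X;z)=\eta\,\zeta_B(z^\top W)\tag{21}$$
whenever $|A|\le3/2$ and $n$ is large. The complementary event has probability smaller than every power of $n$.

We have $E[\zeta_B(Z)\mid B]=0$. For the Hermite polynomials of degrees $1\le j\le k$, Gaussian integration by parts gives
$$E[\zeta_B(Z)\mathrm{He}_j(Z)\mid B]=\sigma^j\Psi^{(j)}(\pi B/2)=0.$$
Standard normals $Z,Z'$ with correlation $t$ satisfy $E[\mathrm{He}_j(Z)\mathrm{He}_l(Z')]=j!\,t^j1\{j=l\}$. Expanding $\zeta_B$ in Hermite polynomials therefore gives
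$$\big|E[\zeta_B(z^\top W)\zeta_B(z'^\top W)]\big|\lesssim|z^\top z'|^k.\tag{22}$$

Draw $z$ uniformly from the sphere. Let $\mathsf M_j$ be the marginal law of the sample when its first $j$ observations come from $P_{1,z}$ and the rest from $P_{0,z}$. Let $\mathcal D$ be the sample with observation $j$ removed. The joint law of $(z,\mathcal D)$ is the same for $\mathsf M_{j-1}$ and $\mathsf M_j$, and $X_j$ is independent of this pair. Thus
$$\operatorname{TV}(\mathsf M_{j-1},\mathsf M_j)=E\Big|\int(p_1-p_0)(X_j;z)\,P(dz\mid\mathcal D)\Big|.$$
Let $z'$ be a fresh draw from the posterior given $\mathcal D$. Then $z,z'$ are conditionally independent with the same law. By (21), Cauchy–Schwarz and (22),
$$\operatorname{TV}(\mathsf M_{j-1},\mathsf M_j)\lesssim\big(E|z^\top z'|^k\big)^{1/2}+n^{-2}.\tag{23}$$

To bound the overlap $z^\top z'$, let $P_*$ have the same law of $X$ and Bernoulli mean $\Lambda(V)$. Then $\chi^2(P_{i,z},P_*)\le Cr^2\sigma^2$. So, given $z$, the likelihood ratio of $\mathcal D$ with respect to $P_*^{\otimes(n-1)}$ has second moment at most $e^{Cnr^2\sigma^2}$.

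If $\mathcal D$ is drawn from $P_*^{\otimes(n-1)}$ and $z'$ is generated from it by the same kernel, then $z'$ is independent of $z$. In that case the spherical cap bound gives $P(|z^\top z'|>t)\le2e^{-(d-2)t^2/2}$. By Cauchy–Schwarz, under the true joint law,
$$P(|z^\top z'|>t)\le\sqrt2\exp\{Cnr^2\sigma^2-(d-2)t^2/4\}.$$
Take $t=n^{-\vartheta/4}$. Then $nr^2=n^{\alpha-\vartheta}$, while $(d-2)t^2\ge n^{\alpha-\vartheta/2}$. The last probability is thus smaller than every power of $n$, and
$$E|z^\top z'|^k\le2n^{-k\vartheta/4}$$
for large $n$. Summing (23) over $j$ gives
$$\operatorname{TV}(\mathsf M_0,\mathsf M_n)\lesssim n^{1-k\vartheta/8}+n^{-1},$$
so this distance tends to zero.

The two values of $\beta_2$ are more than $2\eta$ apart. Hence every estimator has error at least $\eta$ with probability at least $1/2-o(1)$ under one of the two mixtures. The same then holds under some $P_{i,z}^{\otimes n}$. Choosing such $(i,z)$ for each $n$ proves the theorem when $\rho>s(1-\alpha)/2$.

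If instead $\rho>1/2$, use the same construction with any $a\in((1-\alpha)/2,1/2)$, with $\psi=0$ and with a fixed $z$. Admissibility is checked as before. The Kullback–Leibler divergence between the two samples is $O(n\eta^2)\to0$, and the same testing argument applies. ∎
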